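\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathcal{C}}

\title{Cycles of length a power of two in large\\ 3-connected cubic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Erd\H{o}s--Gy\'arf\'as conjecture holds for all but finitely many 3-connected cubic graphs. More generally, for every $\lambda$, every sufficiently large 3-connected cubic graph without 4-cycles has cycles of all even lengths in some interval $[\ell,\lambda\ell]$. Examples show that the second statement needs both the connectivity and the exclusion of 4-cycles.
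\end{abstract}

\section{Introduction}

We write $\C(G)$ for the \emph{cycle spectrum} of a graph $G$, the set of integers that occur as cycle lengths in $G$. Large degrees force $\C(G)$ to contain many consecutive even numbers, see Sudakov and Verstra\"ete~\cite{SV}. Liu and Montgomery~\cite{LiuM} proved that once the average degree exceeds a large constant, these numbers include a power of two. Erd\H{o}s and Gy\'arf\'as~\cite{E} conjectured that minimum degree 3 already forces a cycle whose length is a power of two. This is open even for cubic graphs. Heckman and Krakovski~\cite{HK} proved it for 3-connected cubic planar graphs. For recent work on special classes and on small graphs, see~\cite{Cu,Ga}.

Little is known about the spectrum at degree 3. Bondy and Vince~\cite{BV} found two cycles whose lengths differ by 1 or 2. Lyngsie and Merker~\cite{LM} showed that, for odd $k$, large 3-connected cubic graphs have cycles of all lengths modulo $k$. In the other direction, Merker~\cite{M} constructed, for even $k$, large 3-connected cubic planar graphs with no cycle length in $[k,2k+1]$, and proved that gaps in this class cannot be much wider. The exact width was determined in~\cite{CL,Z}. Such a gap contains a power of two, so the scale at which we look for one cannot be fixed in advance.

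In this article we show that there is always a scale without gaps. Call an interval a \emph{run} of $G$ if all its even integers belong to $\C(G)$. Every run $[\ell,2\ell]$ with $\ell\ge 3$ contains a power of two. Such runs need not exist in 2-connected graphs.

\begin{proposition}
There are arbitrarily large 2-connected cubic graphs of girth 5 that have no run $[\ell,2\ell]$ with $\ell\ge 10$ an integer.
\end{proposition}
\begin{proof}
Take $k\ge3$ copies of the Petersen graph, delete an edge from each, and join the copies in a ring by $k$ new edges. A cycle inside one copy has length at most 9. Every other cycle has length in $[5k,9k]$. A run $[\ell,2\ell]$ would thus satisfy $\ell\ge5k-1$ and $2\ell\le9k$, which is impossible.
\end{proof}

Our main theorem says that 3-connectivity gives runs of any ratio.

\begin{theorem}\label{main}
For every $\lambda\ge2$ there is $n_0$ such that every 3-connected cubic graph with $n\ge n_0$ vertices and no 4-cycle has a run $[\ell,\lambda\ell]$ with $\ell\ge n^{3/4}$.
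\end{theorem}

Since 4 is a power of two, the case $\lambda=2$ gives the following.

\begin{corollary}\label{cor}
All but finitely many 3-connected cubic graphs contain a cycle whose length is a power of two.
\end{corollary}

The number $n_0$ is computable but huge, so we do not settle the conjecture for the remaining graphs. Section~3 shows that Theorem~\ref{main} fails if 4-cycles are allowed. We expect Corollary~\ref{cor} to extend beyond cubic graphs.

\begin{conjecture}
Every 3-connected graph of sufficiently large circumference contains a cycle whose length is a power of two.
\end{conjecture}

The plan of combining coarse control of the length with many local adjustments comes from~\cite{LiuM,LM}. Lemma~\ref{seed} generalises the $\theta$-graph calculation of~\cite{LM} and uses Tutte's method of stable bridges. The use of crossing pairs of chords in Lemma~\ref{diam} follows Gir\~ao, Kittipassorn and Narayanan~\cite{GKN}.

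\section{Proof of Theorem~\ref{main}}

Let $G$ be a 3-connected cubic graph with $n$ vertices and no 4-cycle. A \emph{hole} is an even integer not in $\C(G)$. Suppose for a contradiction that every interval $[\ell,\lambda\ell]$ with $\ell\ge n^{3/4}$ contains a hole. Put $N=\lfloor n^\varepsilon\rfloor$, where $\varepsilon>0$ is small in terms of $\lambda$, and let $n$ be large in terms of both.

We first find a subgraph $H$ whose long cycles can all be finely adjusted in $G$. It follows that a slowly changing sequence of even cycles in $H$ cannot pass a hole. We use this to show that $H$ has large diameter and that certain disjoint paths stay far apart. These properties then let us lengthen a cycle slowly by any constant factor.

We write $|P|$ for the length of a path or cycle, and $\partial X$ for the set of edges of $G$ leaving $X$. An \emph{ear} of a subgraph $Z$ is a nontrivial path that has its ends, but no other vertex and no edge, in $Z$. A \emph{bridge} of $Z$ is an ear with one edge, or a component outside $Z$ together with its edges to $Z$. Its \emph{attachments} are its vertices in $Z$. A \emph{fan} is a family of paths from a vertex to a set, disjoint apart from that vertex. By augmenting paths, a fan can be enlarged to maximum size without losing any of its ends. We use the following standard facts.

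\begin{itemize}
\item In a subcubic graph, edge-disjoint paths are internally disjoint.
\item Being 3-edge-connected is an equivalence relation on the vertices of a graph $J$. Identifying each \emph{class} to a vertex gives a \emph{cactus}, in which every block is an edge or a cycle. If $W$ is a class, every component of $J-W$ sends at most two edges to $W$.
\item If moreover $J$ is 2-connected and subcubic and $|W|\ge4$, each such component sends exactly two edges. We call it, together with these edges, a \emph{part}. Replacing every part by an edge gives a 3-connected cubic graph, the \emph{torso} of $W$. Choosing a path through each part gives its edges lengths.
\item A \emph{side} of a 3-connected cubic graph is a vertex set left by exactly three edges. Two sides are nested, are disjoint, or cover all vertices. Distinct nested sides share at most one leaving edge. A side with more than one vertex induces a 2-connected graph.
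\item A graph with at most $v$ vertices and at least $(1+\eta)v$ edges has a cycle of length $O(\eta^{-1}\log v)$.
\end{itemize}

We also use three published theorems.

\begin{description}
\item[(T1)] \cite{LYZ} Let $F$ be a 2-connected cubic multigraph with $p$ marked vertices and with edges $e,f$ such that every 2-edge-cut separates $e$ from $f$. Then some cycle of $F$ contains at least $0.9p^{0.8}$ marked vertices.
\item[(T2)] \cite{LM,COY} If a 2-connected subcubic graph has exactly three vertices of degree 2, then any two of them are joined by two paths whose lengths differ by 1 or 2.
\item[(T3)] \cite{conf} Suppose every vertex outside a set $R$ can send one unit of flow to $R$ so that at most $\kappa$ units meet any vertex. Then there is a spanning forest in which each tree has exactly one vertex in $R$ and at most $\kappa(1+\ln|R|)+1$ vertices.
\end{description}

\subsection*{Local changes of length}

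Call a family of cycles or path systems \emph{flexible} if the differences of their lengths generate a group containing 2. A \emph{seed} is a 2-connected subcubic graph with a vertex, its \emph{root}, that has three neighbours and is 3-edge-connected to each of them.

\begin{lemma}\label{seed}
Let $J$ be a 2-connected subcubic graph with real edge lengths. Suppose $J$ contains a seed whose root $v$ is incident with three edges of length 1. Then the following families are flexible:
\begin{description}
\item[(i)] the cycles through any given edge not incident with $v$;
\item[(ii)] the cycles through any two given 3-edge-connected vertices $s,t\ne v$.
\end{description}
\end{lemma}
\begin{proof}
Pass to the torso of the class of $v$, which keeps the three edges at $v$. In (i), replace the given edge by the edge of the torso that represents it. In (ii), if $s,t$ are not in this class, they lie in one part. Some cycle contains $s,t,v$, as one sees by joining $v$ to three internally disjoint $s$--$t$ paths. So some path through the part contains $s$ and $t$, and we are in case (i).

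We may thus assume that $J$ is 3-connected and cubic. In (i), let $s,t$ be the ends of the given edge. Consider the cycles through $s$ and $t$ that contain the edge $st$ if it exists. Write $\equiv$ for congruence modulo the group generated by the differences of their lengths.

Let $\Theta$ be a union of three internally disjoint $s$--$t$ paths $P_1,P_2,P_3$. Call a bridge of $\Theta$ \emph{stable} if it attaches to two different paths. Choose $\Theta$ so that as many vertices outside $\Theta$ as possible lie in stable bridges. Suppose some bridge attaches only to $P_1$. Each such bridge spans a subpath between its extreme attachments. Let $Q$ be a component of the union of these subpaths. By 3-edge-connectivity some $z\in Q$ is an attachment of a stable bridge, and $z$ is an inner vertex of one of the subpaths. Rerouting $P_1$ through the corresponding bridge moves $z$ into a stable bridge and removes no vertex from one. This contradiction shows that all bridges are stable.

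For an attachment $x\in P_i$, let $p(x)$ be the length of $P_i$ from $s$ to $x$. Let $R$ be an ear from $x\in P_i$ to $y\in P_j$ with $i\ne j$. The third path forms a cycle with $P_j$, and also with the path that follows $P_i$, $R$ and $P_j$. Hence $|R|\equiv p(y)-p(x)$, and by symmetry $|R|\equiv p(x)-p(y)$. By stability, $2p(x)\equiv2p(y)$ for any two attachments of one bridge. An ear with both ends on $P_i$ can replace the subpath between them. So $|R|\equiv p(x)-p(y)$ for every ear and both orders of its ends. Therefore every fan $L_1,L_2,L_3$ to $\Theta$ satisfies
\[2|L_1|=(|L_1|+|L_2|)+(|L_1|+|L_3|)-(|L_2|+|L_3|)\equiv0.\]

We claim that $2|g|\equiv0$ for every edge $g=uu'$ not in $\Theta$. This suffices, since $v$ is incident with such an edge. If $g$ is an ear, we are done. Otherwise let $u\notin\Theta$, and take a fan $L_1,L_2,L_3$ from $u$ with $g$ in $L_1$. We may assume $L_1\neq g$. In $J-g$ there is a fan $L,L'$ from $u'$ to $\Theta\cup L_2\cup L_3$ in which $L$ ends where $L_1$ does. By symmetry, $L'$ does not end on $L_3$. Now $g+L$ belongs to a fan from $u$. Also $L$ belongs to a fan from $u'$, whose other paths are $g+L_3$ and $L'$, continued along $L_2$ if necessary. Thus $2|g|=2|g+L|-2|L|\equiv0$.
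\end{proof}

The next lemma deals with two paths that pass through a small cut together.

\begin{lemma}\label{four}
Let $X\subset V(G)$ with $|\partial X|=4$ and $|X|>2$, and split $\partial X$ into two pairs. A \emph{linkage} consists of two disjoint paths in $G[X]$ that join the first pair to the second, in either order. If a linkage exists, then the linkages form a flexible family.
\end{lemma}
\begin{proof}
Take a counterexample with $X$ minimal. Work modulo the group generated by the differences of lengths, so that $1\not\equiv0$ and $2\not\equiv0$. Let $P_1,P_2$ be a shortest linkage, oriented from the first pair to the second. Ears and bridges are those of $P_1\cup P_2$ in $G[X]$.

An ear with both ends on $P_i$ can replace the subpath between them, its \emph{span}. Two disjoint ears from $P_1$ to $P_2$ \emph{cross} if their ends come in opposite orders, and then they can replace the two subpaths between their ends. In both cases the new length is at least the old one and is congruent to it. Adding such congruences gives (a) and (b) below. The absence of 4-cycles and (T2) give (c).
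\begin{description}
\item[(a)] If a fan of three paths ends on $P_i$, then its middle path $L$ has $2|L|\equiv0$.
\item[(b)] If a path $L$ outside the linkage joins two crossing ears, then $2|L|\equiv0$.
\item[(c)] No vertex outside the linkage has two neighbours on $P_i$. No ear with both ends on $P_i$ meets a side that has more than one vertex and lies outside the linkage.
\end{description}

Suppose a bridge has three attachments on $P_1$. Let $Q$ be an ear in it joining the first and the last. Let $x$ be another one, with neighbour $z$ in the bridge. By (a), $z$ lies on no ear whose span has $x$ as an inner vertex. Hence $z\notin Q$, and there is a fan from $z$ to $Q\cup P_1\cup P_2$ consisting of $zx$, a path $M_1$ to an inner vertex $u$ of $Q$, and a path $M_2$ which must end at some $y\in P_2$. For this $x$, choose $Q,M_1,M_2$ with $M_1$ shortest.

Delete the linkage and $(M_1\cup M_2)-u$, and let $Y$ be the component containing $u$. Only the last edge of $M_1$ joins $Y$ to $(M_1\cup M_2)-u$, as any other edge would shorten $M_1$ or put $z$ on a forbidden ear. Suppose $Y$ has no neighbour on $P_2$. Then its only neighbours on $P_1$ are the ends of $Q$, since the fan for a further one would lead through $Y$ to $P_2$. So $Y$ is a side, contrary to (c).

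There is thus a path through $Y$ from a vertex $u'\ne u$ of $Q$ to some $y'\in P_2$, meeting $Q$ only in $u'$. By reversing the orientation we may assume that $y$ precedes $y'$. Let $R$ be the ear that follows $Q$ from its start to $u'$ and goes on to $y'$. It crosses the ear $xz+M_2$. If $u\in R$, then (b) gives $2|M_1|\equiv0$. Otherwise $R$ also crosses the ear that follows $Q$ from its end back to $u$, then $M_1$ and $M_2$. Subtracting the two instances of (b) gives $2|M_1|\equiv0$ again. But (a) gives $2(|M_1|+1)\equiv0$, a contradiction.

By symmetry and (c), every component $Y$ outside the linkage therefore has attachments $x,x'$ on $P_1$ and $y,y'$ on $P_2$, in this order, and no others. If $Y$ contains a linkage from $\{x,y\}$ to $\{x',y'\}$, then $|Y|=2$ by minimality. If not, one edge splits $Y$ into two sides, and $|Y|=2$ by (c). By (b) and (c), $Y=\{z,z'\}$, where $z$ is adjacent to $x,y$ and $z'$ to $x',y'$. Both spans have length 3.

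Rerouting $P_1$ through $zz'$ gives another shortest linkage. Applying what we have proved to it, the successor of $x$ on $P_1$ has a neighbour on $P_2$. Let this neighbour have position $j$, where $y$ and $y'$ have positions 0 and 3. If $j<3$, the edge crosses $xzz'y'$, and using both changes the length by $j$. So $j\in\{1,2\}$ and $j\equiv0$, which is false. If $j>3$, the edge crosses $yzz'x'$, and using both shortens the linkage.

Hence all bridges are single edges, and they join $P_1$ to $P_2$. Two crossing ones would shorten the linkage or form a 4-cycle. So none cross, and two consecutive ones form a 4-cycle, a contradiction.
\end{proof}

A \emph{core} is a 2-connected subgraph $S$ of $G$ that contains five disjoint seeds and satisfies one of the following:
\begin{description}
\item[(A)] the five roots are pairwise 3-edge-connected in $S$;
\item[(B)] $S$ is induced and $|\partial V(S)|\le4$.
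\end{description}

\begin{lemma}\label{core}
Let $S$ be a core.
\begin{description}
\item[(i)] One of the five roots, which we call the \emph{centre}, has this property: every subset of $V(S)$ that contains it and is left by at most two edges of $S$ contains a seed.
\item[(ii)] Let $J$ be obtained from a subgraph of $G$ by contracting two connected sets to vertices $s,t$ of degree 2, with $S\subseteq J-s-t$. If some cycle contains $s,t$ and the centre, then the cycles through $s$ and $t$ are flexible.
\end{description}
\end{lemma}
\begin{proof}
(i) A set left by at most two edges of $S$ splits at most one of the five seeds. So a set violating (i) contains only one root, which settles type (A). In type (B), suppose each root lies in such a set, and choose these five sets minimal. They are disjoint, because the numbers of edges leaving $Z\setminus Z'$ and $Z'\setminus Z$ sum to at most the numbers leaving $Z$ and $Z'$. Each of them meets an edge of $\partial V(S)$, which is impossible.

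(ii) We may assume $J$ is 2-connected. Call the two $s$--$t$ paths of a cycle its \emph{strands}. We use the following observation.
\begin{description}
\item[$(*)$] Suppose exactly one strand of some cycle meets a 2-connected subgraph $A$ that contains a seed. Then we may reroute it freely between its first and last vertices in $A$. Lemma~\ref{seed}(i), applied to $A$ plus an edge between these vertices, gives flexibility.
\end{description}
In type (B), the given cycle uses two or four edges leaving $S$, so $(*)$ or Lemma~\ref{four} applies.

In type (A), pass to the torso of the class containing the roots, and let $e,f$ represent the parts containing $s,t$. Every cycle through $e$ and $f$ lifts to a cycle through $s$ and $t$. If $e=f$, apply Lemma~\ref{seed}(i). Otherwise three of the seeds give disjoint seeds of the torso that avoid $e$ and $f$. If a cycle through $e,f$ misses one of them, then two of three disjoint paths from this seed to the cycle end on the same strand. We can then reroute this strand and apply $(*)$. So we may assume that both strands of every cycle through $e,f$ meet all three seeds.

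Contract the three seeds, and take two edge-disjoint paths from the midpoint of $e$ to the midpoint of $f$ with the fewest edges. They visit their common vertices in the same order. Since seeds are 2-connected, the paths expand to a cycle through $e,f$, so both visit all three seeds, say in the order $A_1,A_2,A_3$. Closing them in $A_1$ and in $A_3$ gives disjoint cycles $Z\ni e$ and $Z'\ni f$ that miss $A_2$.

Take three disjoint $Z$--$Z'$ paths. Any two of them form a cycle through $e,f$ with an arc of $Z$ and an arc of $Z'$, so $A_2$ meets them. In the union of these paths and $A_2$, identify the three ends on $Z$, and also those on $Z'$. Adjust the lengths of the three edges at each new vertex so that each pair of them accounts for the corresponding arc. Now Lemma~\ref{seed}(ii) applies.
\end{proof}

\subsection*{A subgraph whose long cycles can be adjusted}

We show next that small cores can be found throughout $G$.

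\begin{lemma}\label{pack}
If $\emptyset\ne X\subseteq V(G)$ and $|\partial X|\le|X|/\log^3n$, then $G[X]$ contains a core with $(\log n)^{O(1)}$ vertices.
\end{lemma}
\begin{proof}
We first describe a construction for any $X$ with $|\partial X|\le\eta|X|$, where $\log^{-3}n\le\eta<1$. Note that $|X|\ge1/\eta$. Call a cycle of $G[X]$ \emph{short} if it has length at most a suitable $O(\eta^{-1}\log n)$. Repeatedly deleting an edge of a short cycle leaves fewer than $(1+\eta)|X|$ edges. So the short cycles span a subspace of codimension $O(\eta|X|)$ in the cycle space.

A \emph{local cut} is a set of one or two edges that meets every short cycle in an even number of edges. As linear forms on the cycle space, the local cuts span a space of dimension $O(\eta|X|)$. Choose a basis among them and delete its edges from $G[X]$, obtaining a graph $F$. Every cycle of $F$ meets every local cut evenly.

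Call an edge of $F$ \emph{solid} if its ends lie in the same class of $F$. A solid edge $g$ is in no local cut. So we can take a short cycle through $g$ and, for each other edge of this cycle, a short cycle containing exactly one of the two edges. Their union, the \emph{certificate} of $g$, is 2-connected and has $O(\eta^{-2}\log^2n)$ vertices. The ends of $g$ are 3-edge-connected in it.

Call a class a \emph{bead} if it has at most $1/\eta$ vertices, all of degree 3 in $F$, and lies in exactly two blocks of the cactus, both 2-cycles. An edge between two beads is a \emph{link}. The graph $F$ has $d=O(\eta|X|)$ vertices of degree less than 3. Every nonempty set other than $V(G)$ that is left by at most two edges of $F$ contains one of them. Hence $F$ has at most $2d$ cut-edges. Also the block forest of the cactus has at most $d$ leaves, so its nodes of degree at least 3 have total degree at most $3d$. Classes that fail to be beads only by their size are left by at most $4\eta|X|$ edges. It follows that all but $O(\eta|X|)$ edges of $G[X]$ are solid or links.

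Let first $\eta$ be a small constant. We claim that some vertex is incident with three solid edges. This is clear if there is no link. If there is a link and the claim fails, then every vertex of its two beads is incident with an edge leaving its bead. By parity these beads have 2 or 4 vertices. A bead with 4 vertices is then a 4-cycle, and two linked beads with 2 vertices form one. This proves the claim. The three certificates form a seed with $O(\log^2n)$ vertices.

Now let $\eta=\log^{-3}n$. We may assume $G[X]$ is connected. Applying the previous paragraph repeatedly gives $\Omega(|X|/\log^2n)$ disjoint seeds of this size. Split a spanning tree of $G[X]$ into subtrees that contain between 10 and 30 roots each. At least half of the subtrees have $O(\log^2n)$ vertices. Add to each subtree the seeds whose roots it contains. An edge lies in at most two of the resulting graphs, so one of the small ones, say $\Gamma$, has only solid edges and links.

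If all edges of $\Gamma$ are solid, their certificates form a core of type (A). Otherwise $\Gamma$ meets only beads, and these form a path in the cactus. Their union has $(\log n)^{O(1)}$ vertices, is left by four edges, and contains ten disjoint seeds. By 3-edge-connectivity it is connected and has at most one cut-edge. One of its at most two 2-connected pieces is a core of type (B).
\end{proof}

Two even cycles $C,C'$ \emph{straddle} a number $m$ if
\[|C|\le m-\sqrt n,\qquad |C'|\ge m+\sqrt n,\qquad |E(C)\triangle E(C')|\le m/\sqrt N.\]

\begin{lemma}\label{flex}
For some $q=(\log n)^{O(1)}$, $G$ contains a subdivision $H$ of a 3-connected cubic graph with at least $n/q$ vertices, in which each edge is replaced by a path of length at most $3q$, such that no two cycles of $H$ straddle a hole $m\ge n^{0.77}$.
\end{lemma}
\begin{proof}
Take a maximal family of disjoint cores of the size given by Lemma~\ref{pack}. Every nonempty set $X$ of other vertices has $|\partial X|>|X|/\log^3n$. By the max-flow min-cut theorem, each of these vertices can send one unit to the cores with at most $\log^3n$ units on any edge. By (T3), we can partition $V(G)$ into \emph{cells} of at most $q=(\log n)^{O(1)}$ vertices, each consisting of a core with some trees attached. Call an edge \emph{loose} if it is in none of the cores and trees.

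Delete loose edges as long as the centres remain pairwise 3-edge-connected. Let $J$ be the block of the resulting graph that contains the centres. Then every loose edge of $J$ lies in a 3-edge-cut of $J$ that separates two centres. A set that contains no centre and is left by $j$ edges of $J$ meets at most $j$ cells. Let $H_0$ be the torso of the class of the centres, and let $H\subseteq J$ be a corresponding subdivision. The stated bounds hold.

Call an edge of $H_0$ \emph{free} if it is a loose edge $g$ or represents a part containing a loose edge $g$. The cut through $g$ induces a 3-edge-cut of $H_0$ containing the free edge, and $g$ is its only edge in that part. In particular no core passes through a free edge. For a side $X$ of $H_0$, let $\hat X$ consist of $X$ and all parts attached only to $X$. It is left by three edges of $J$, so it splits at most one core.

Suppose $C,C'$ straddle an even number $m\ge n^{0.77}$. The cycle $C$ uses $\Omega(m/q^2)$ free edges. Among the sides with a given nontrivial set of centres there are a smallest $X$ and a largest $Y$, and $|\hat Y\setminus\hat X|\le6q$. So all these sides together are left by only $O(q)$ edges. We can therefore choose $\Omega(m/q^3)$ sides that avoid a fixed centre, contain distinct nonempty sets of centres, and are each left by a free edge of $C$.

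These sides form a laminar family. It has $\Omega(m/q^3)$ minimal members $X$, or it has $\Omega(m/q^3)$ disjoint chains $X_0\subset\dots\subset X_{15}$ in which each member is the only maximal member properly inside the next. Define the \emph{zones} to be the sets $\hat X$ in the first case and the sets $\hat X_{15}\setminus\hat X_0$ in the second. They are pairwise disjoint. We claim that the ways of rerouting $C$ inside any one zone form a flexible family.

In the first case, $\hat X$ contains a centre and is left by at most two edges of its core. By Lemma~\ref{core}(i) it contains a seed. It induces a 2-connected subgraph of $J$ which $C$ meets in a single path, so Lemma~\ref{seed}(i) applies.

In the second case, contract $\hat X_0$ to $s$ and the complement of $\hat X_{15}$ to $t$. Delete the edge at $s$ and the edge at $t$ that $C$ does not use, and call the result $J'$. Every cycle of $J'$ through $s,t$ gives a rerouting of $C$. Each of the five layers $\hat X_{3i+3}\setminus\hat X_{3i}$ contains three centres, and hence a whole core.

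Contract $C$ in $J'$, and remove the class of the new vertex. Let $Y$ be a remaining component that contains a centre. It is left by at most two edges of $J'$, so it meets one of the two deleted edges. There are thus at most two such components. If $Y$ has a centre in some layer, its intersection with this layer is left by at least three edges of $J$. At most two of these lie in the cuts bounding the layer, as $Y$ misses $C$. So one of them leaves $Y$ in $J'$. Hence $Y$ has centres in at most two layers.

Consequently the centre of one of our five cores lies on $C$ or has three edge-disjoint paths to $C$ in $J'$. Two of these end on the same strand, so some cycle contains $s,t$ and this centre. Lemma~\ref{core}(ii) proves the claim.

Discard the zones that meet an edge of $E(C)\triangle E(C')$, and then the larger half of the rest. This leaves $b=\Omega(m/q^3)$ zones with $O(n/b)$ vertices each. The cycle $C'$ agrees with $C$ on these zones and, by parity, on the cuts bounding them. So it has the same reroutings. Reroutings in different zones can be combined.

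Let $A_i\subseteq[-M,M]$ be the set of changes of length available in the $i$th zone, where $M=O(n/b)$. Then $0\in A_i$, and $A_i$ generates a group containing 2. Also $M\le n^{0.23+o(1)}$, so $M^2\le\sqrt n$ and $M^3=o(b)$.

Suppose at least half of the sets $A_i$ have a positive element. Some $4M^2$ of them contain the same $d>0$. Add up $M$ further sets one at a time. At some step the sum does not grow modulo $d$. It is then invariant under adding 2, so it contains all even residues modulo $d$. Together with the multiples of $d$, we obtain every even number in $[M^2,3M^2]$. The remaining sets with a positive element, taken in pairs, supply even increments between 2 and $2M$. So every even number in $[M^2,b/4]$ is a possible change. This includes $m-|C|$, and thus $m\in\C(G)$. If most of the sets have a negative element, we argue in the same way with $C'$.
\end{proof}

We fix $H$ from now on, and let $D$ be its diameter. We will use Lemma~\ref{flex} also in the following form.
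\begin{description}
\item[$(**)$] Let $m\ge n^{0.77}$ be a hole. There is no sequence of even cycles of $H$ whose lengths grow from at most $m-\sqrt n$ to at least $m+\sqrt n$, in which each step adds at least $2\sqrt n$ to the length and changes at most $m/(2\sqrt N)$ edges.
\end{description}
Indeed, two cycles at most two steps apart would straddle $m$.

\subsection*{The diameter of $H$}

We need a version of (T1) for even cycles.

\begin{lemma}\label{even}
If $p$ branch vertices of $H$ are marked and $p$ is large, then some even cycle of $H$ contains at least $\kappa=p^{0.8}/100$ of them.
\end{lemma}
\begin{proof}
We work in $H_0$, where parity refers to lengths in $H$. Suppose that a 3-connected cubic graph has at least $p/20$ marked vertices and an edge $f$ that lies on all odd cycles. Delete $f$ and suppress its ends. Every 2-edge-cut now separates the two new edges, so (T1) gives the required even cycle. We reduce to this situation.

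Assume the lemma fails. By (T1) some cycle $C$ has $90\kappa$ marked vertices, and it is odd. Every ear of $C$ forms an even cycle with exactly one arc of $C$, its \emph{span}, and this arc has fewer than $\kappa$ marked vertices. Split $C$ into consecutive arcs $A_1,\dots,A_{20}$ with at least $4\kappa$ marked vertices each. The attachments of any bridge lie in two consecutive arcs.

Consider a subgraph consisting of $C$ and some of its bridges. If an edge $g$ of $C$ is in no span of an ear of this subgraph, then all its odd cycles contain $g$. Indeed, a cycle that avoids $g$ and meets $C$ is a sum of even cycles formed by ears and their spans. An odd cycle missing $C$ would give two ears of different parity with the same ends, and one of their spans would contain $g$. So we may assume that every edge of $C$ is in some span.

By symmetry, a set $T$ of at least $p/20$ marked vertices lies in $A_1$ and the bridges attached to it. Delete all bridges attached to $A_{11}$. Then any edge of $A_{11}$ lies on all odd cycles. Suppose a cut with at most two edges now separates $T$. It must consist of two edges of $C$, since otherwise it gives such a cut of $H_0$. Some deleted bridge has attachments on both sides of the cut, so one of the two edges lies in the arc formed by $A_{10},A_{11},A_{12}$. The other lies in $A_1$. A span containing the latter edge belongs to an undeleted ear that crosses the cut, a contradiction. Hence $T$ lies in one class, and we apply the first paragraph to its torso.
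\end{proof}

Let $L$ be the length of a longest even cycle of $H$. Lemma~\ref{even} gives $L\ge n^{0.8-o(1)}$.

\begin{lemma}\label{diam}
We have $L\le N^4D$. In particular $D\ge n^{0.79}$.
\end{lemma}
\begin{proof}
Suppose not, and put $w=20(D+\sqrt n)$. Let $C$ be an even cycle of length $\ell\ge N^3w$. A \emph{step} is an even cycle of length at most $\ell-2\sqrt n$ that differs from $C$ in at most $\ell/N$ edges. It suffices to find a step, since repeated steps from a longest even cycle contradict $(**)$ for a hole in $[L/(2\lambda),L/2]$. So assume there is no step, and put $a=\ell/(100N)$.

An ear of $C$ is even or odd according to the cycles it forms with $C$. A \emph{shortcut} is a path of length at most $2D$ whose ends are at distance between $w$ and $20a$ along $C$, and which meets $C$ only in the shorter arc between them. Using it in place of this arc must give an odd cycle. So every shortcut contains an odd ear $O$. It is enough to find a second shortcut that misses $O$ and whose arc misses that of the first. Using it together with $O$ gives a step.

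Let $O$ be any ear of length at most $2D$. Among vertices of $C$ at pairwise distances between $w$ and $20a$ along $C$, at most two can be joined to the interior of $O$ by paths of length at most $D$ outside $C$. Otherwise we get a tree with three leaves on $C$. Its three ears cannot all be odd, and an even one gives a step.

Let $I$ be an arc of length $a$. Fix at most three ears of length at most $2D$, called obstacles, whose ends are at distance more than $5a$ from $I$ along $C$. Choose $\Omega(N^2)$ vertices $x\in I$ spaced $10w$ apart. From each $x$ follow a shortest path to the opposite vertex of $C$. Stop at the first vertex that is in the interior of an obstacle, or on $C$ at distance more than $w$ from $x$. By the previous paragraph, at most six paths stop at obstacles, and we discard them.

If a path stops within distance $4a$ of $x$ along $C$, it contains a shortcut. Otherwise it ends with an ear from within $w$ of $x$ to beyond $4a$. If two of these ears meet, we again get a shortcut. If they are disjoint, cut $C$ into $O(N)$ arcs of length at most $a$, also cutting at the ends of the obstacles. Four of the ears have the same parity and have their far ends in the same arc. No two of them cross, since they could replace the two short arcs between their ends and give a step. Call four such parallel ears a \emph{ladder}. We have found either a ladder, or a shortcut whose arc is within $5a$ of $I$, and in both cases it misses the obstacles.

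If there is no ladder at all, we apply this to two distant arcs $I$, the second time with $O$ as an obstacle, and we are done.

Now let $R,R'$ be two ears of a ladder, and let $A$ be the arc cut off by $R'$ that contains the ends of $R$. Let $O$ be empty or an ear of length at most $2D$ with ends outside $A$. Assume that $|A|>20a$ or that $R$ misses $O$. We show by induction on $|A|$ that some shortcut misses $O$ and has its arc in $A$.

If $|A|\le20a$, take $R$. Otherwise choose $I$ in the middle of $A$, with obstacles $R,R',O$. We may assume that we get a ladder. If its far ends are in $A$, we apply induction to two of its ears. If they are outside $A$, two of its ears cross both $R$ and $R'$. Adding these four ears and deleting the four short arcs between neighbouring ends gives a single even cycle, which is a step. This completes the induction.

Finally, the first two and the last two ears of a ladder cut off disjoint arcs, one of which is longer than $20a$. We find the first shortcut in the other arc, and the second shortcut in the long one.
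\end{proof}

\subsection*{Lengthening paths}

Two internally disjoint paths in a graph $F$ form a \emph{tight pair} if they have minimum total length among all such pairs in $F$ that join their first vertices to their last vertices, in either order. They may share their first or their last vertex.

\begin{lemma}\label{apart}
For every $\theta>0$ there is $c(\theta)$ with the following property. Let $P_1,P_2$ be a tight pair of total length $T$ in a subgraph $F$ of $H$, and let $h\ge n^{0.78}$. Then at most $\theta T+N^{c(\theta)}h$ vertices of $P_1$ are within distance $h$ of $P_2$ in $F$.
\end{lemma}
\begin{proof}
Suppose not, so that $T\ge N^{c(\theta)}h$. We may assume $h$ is an integer. A \emph{rung} is an ear of length at most $h$ from $P_1$ to $P_2$. By tightness, every vertex counted is within distance $h$ along $P_1$ of the start of a rung or of a common end. So there are at least $\theta T/(15h)$ rungs that start $6h$ apart. By tightness again, they are internally disjoint and no two cross.

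Let $\tau(R)\in[0,T]$ be the sum of the positions of the ends of $R$ on the two paths. Two rungs $R,R'$ bound a cycle of length $|\tau(R)-\tau(R')|+|R|+|R'|$. Keep at least half of the rungs, so that $\tau(R)+|R|$ has constant parity. Then all these cycles are even.

Put $h_i=2hN^i$, and let $j$ be a large constant depending on $\theta$. We may assume $h_j\le T$. Extend $[0,T]$ to an interval of length at most $2T$ that is a union of blocks of length $h_j$. Let $\alpha_i$ be the proportion of its blocks of length $h_i$ that contain a value of $\tau$. As $\alpha_0\ge\theta/30$ and $\alpha_j\le 1$, some $i<j$ has $\alpha_{i+1}\le1.01\alpha_i$. So in some block of length $h_{i+1}$, at least $0.99N$ of the $N$ subblocks contain a value.

Take a hole $m\in[h_{i+1}/(2\lambda),h_{i+1}/2]$, and put $y=\lfloor m/h_i\rfloor$. For some $x\le N/4$, the subblocks numbered $x$, $x+y-4$ and $x+y+4$ all contain a value. The cycles bounded by the first of these rungs and each of the other two straddle $m$, a contradiction.
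\end{proof}

In particular, a tight pair in a graph of diameter at most $h$ has total length $O(N^{c(1/4)}h)$.

Put $r_k=D/N^k$. We only use values of $k$ bounded in terms of $\lambda$, so $r_k\ge n^{0.78}$ if $\varepsilon$ is small. A \emph{$k$-neck} is an edge of $H$ on no cycle of length at most $r_k$. The \emph{$k$-clusters} are the components left after deleting all $k$-necks. Each is a single vertex or is 2-connected, and every $(k+1)$-cluster lies in a $k$-cluster.

\begin{lemma}\label{clusters}
There is an absolute constant $c$ such that, for $k\ge1$, there are fewer than $N^{ck}$ $k$-necks, and every $k$-cluster has diameter at most $r_{k-c}$.
\end{lemma}
\begin{proof}
Write $r=r_k$. By Lemmas~\ref{even} and~\ref{diam}, a set of branch vertices at pairwise distance at least $r/10$ has size at most $p=(1000N^{k+4})^{1.25}$. Let $x$ belong to a maximal such set. It suffices to show that $O(pq)$ necks have both ends within distance $r/8$ of $x$.

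Let $F$ be the ball of radius $\lfloor2r/5\rfloor$ around $x$. Its cycle space is spanned by cycles of length at most $r$, so these necks are cut-edges of $F$. They divide $F$ into pieces which form a tree. Consider a piece not containing $x$ that is a leaf, or that has degree 2 and contains a branch vertex. It meets an edge leaving $F$, so it has a vertex on the boundary of $F$. Two such vertices in different pieces are more than $r/8$ apart, as otherwise one of our necks would lie on a cycle of length at most $r$. So there are at most $p$ such pieces, and the tree has $O(pq)$ edges.

Next let $P$ be a shortest $x$--$y$ path in a cluster. Let $F$ be a union of cycles of length at most $r$, one through each edge of $P$. It is 2-connected, so it has a tight pair of $x$--$y$ paths. Each of the two paths attains every distance from $x$ up to $|P|$, measured in the cluster, and stays within $r/2$ of $P$. So each of their vertices is within $2r$ of the other path in $F$. Lemma~\ref{apart} with $\theta=1/4$ bounds their length, and hence $|P|$.
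\end{proof}

We take $c$ to be an integer with $c>c(1/4)$ and $c\ge\max\{c(1/100),2\}$.

The \emph{$k$-portions} of a path $Q$ are defined greedily. The first runs from the start of $Q$ to the last vertex of $Q$ in the same $k$-cluster, the next begins at the following vertex, and so on. They belong to distinct clusters and are joined by necks.

To \emph{straighten} $Q$ away from a set $Y$, we carry out the same procedure using only the clusters that miss $Y$, and we replace each portion by a shortest path in its cluster. We call these new subpaths \emph{passages}. The new path meets the cluster of a passage only in that passage. Each of its other edges is a neck, or an edge of $Q$ in a cluster meeting $Y$. If $Q$ is a shortest path among those internally avoiding $Y$, in a graph that contains these clusters, then straightening does not shorten it.

\begin{lemma}\label{long}
Fix $\rho\ge1$ and $k,e\ge1$, and let $\varepsilon$ be small in terms of them. If $x,y$ are at distance $d$ in a $k$-cluster $X$, then $X$ has an $x$--$y$ path of length between $\rho d-r_e$ and $r_{k-c-1}$.
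\end{lemma}
\begin{proof}
The statement holds for $\rho=1$. We show that if it holds for $\rho$ and all $k,e$, then it holds for $(1+\gamma)\rho$, where $\gamma>0$ is absolute. We may assume $e\ge\max\{k,c\}$ and $d\ge r_{e+1}$. Put
\[k_1=3ce,\qquad k_2=8ck_1,\qquad k_3=2ck_2,\qquad B=2^{4c},\]
and let $k_4$ be large in terms of $k_3$. All straightening below uses $k_4$-clusters.

We will find an $x$--$y$ path in $X$ whose passages have total length at least $(1+\gamma)d$, and which meets their clusters nowhere else. Applying the statement for $\rho$ in these clusters, with $ck_4+e$ in place of $e$, gives a path of length at least $(1+\gamma)\rho d-r_e$. All our changes can be made one at a time, starting from a shortest path, and each adds at most $r_k$ to the length. For the tight pairs used below, this follows from the remark after Lemma~\ref{apart}. We stop as soon as the required length is reached, which gives the upper bound.

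Let $P$ be a shortest $x$--$y$ path in $X$. Distances are measured in $X$ unless stated otherwise. The \emph{position} of a vertex is its distance from $x$, and its \emph{depth} is its distance from $P$. Let $u_p$ be the vertex of $P$ with position $p$. A vertex with position $p\le d$ and depth $h$ is within $2h$ of $u_p$.

For each nontrivial $k_2$-portion of $P$, take a tight pair between its ends in its $k_2$-cluster. Let $T$ be the total length of all these pairs. Suppose $T\ge3d$. Replace each portion by the longer path of its pair, straightened away from the other path. By Lemma~\ref{apart} with $\theta=1/100$, the passages have total length at least $0.49T-o(d)\ge1.4d$, as required. So assume $T<3d$.

Call $p\in[0,d]$ \emph{good} if
\begin{itemize}
\item some vertex with position $p$ has depth between $2r_{k_3}$ and $r_{k_2-c}$, and
\item $p$ differs by more than $100Br_{k_1}$ from $0$, from $d$, and from the position of every end of a $k$-neck in $X$.
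\end{itemize}
We claim that at least $0.9d$ positions are good. The second condition excludes only $o(d)$ of them. Both paths of a tight pair attain every position of their portion. By Lemma~\ref{apart}, for all but $0.03d+o(d)$ positions $p$, they have vertices with position $p$ that are more than $8r_{k_3}$ apart in their $k_2$-cluster. These vertices are also that far apart in $X$, unless $p$ is within $8r_{k_3}$ of the position of an end of a $k_2$-neck. This excludes another $o(d)$ positions. One of the two vertices is then more than $4r_{k_3}$ from $u_p$, which proves the claim.

Let $X_h$ be the subgraph of $X$ induced by the vertices of depth at most $h$. For $r_{k_3}\le h\le r_{k_1}$, an \emph{$h$-hub} is a branch vertex of depth between $h/2$ and $h$ that has three edge-disjoint paths to $P$ in $X_{Bh}$. It \emph{covers} the positions within $6h$ of its own.

\medskip\noindent\emph{At least $d/2$ good positions are covered.}
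Suppose not. An \emph{$h$-tooth} is a path in $X_h$ from $P$ to a branch vertex of depth at least $h/2$, its \emph{tip}. We require the position of the tip to be within $6h$ of an uncovered good position, so the tip is not an $h$-hub. By the pigeonhole principle there is a power of two $h$, with $r_{k_3}\le h\le4r_{k_2-c}$, for which shortest paths to $P$ give $\Omega(d/(h\log n))$ edge-disjoint $h$-teeth.

We show that from any family of edge-disjoint $h$-teeth with $Bh\le r_{k_1}$, we get at least half as many edge-disjoint $Bh$-teeth. Contract $P$ in $X_{Bh}$, and remove the class of the new vertex. Every tip lies in a remaining component $Y$, which is left by at most two edges of $X_{Bh}$. So $Y$ contains at most two tips. Keep one tooth for each such $Y$. No kept tooth passes through the component of another.

Every vertex of $Y$ is within $Bh$ of one of the edges leaving $Y$ in $X_{Bh}$, so $Y$ has diameter at most $5Bh$. By goodness, it meets no $k$-neck. As $Y$ contains a branch vertex, a third edge of $H$ leaves it, and this edge leads to depth greater than $Bh$. Hence $Y$ has a branch vertex of depth at least $Bh/2$. Redirect the tooth inside $Y$ to this vertex. Since $6h+5Bh\le6Bh$, we obtain a $Bh$-tooth.

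Repeat this until $h>r_{k_1}/B$. In total we lose a factor of at most $N^{k_3/(4c)}=N^{k_2/2}$. So at least $N^{k_2/2-c-e-2}>N^{2ck_1}$ edge-disjoint teeth remain. Each is too deep to lie in a $(k_1+c+1)$-cluster, so it contains a $(k_1+c+1)$-neck. This contradicts Lemma~\ref{clusters}.

\medskip\noindent\emph{Every $h$-hub $z$ that covers a good position gives a gain of $h/4$.}
Let $p$ be the position of $z$. We first show that $z$ has three edge-disjoint paths to $P$ within the ball of radius $40Bh$ around it. Suppose that at most two edges separate $z$ from $P$ in this ball. One of the three paths in $X_{Bh}$ avoids them, so it leaves the ball. Before doing so it has vertices at distances $10Bh$, $20Bh$ and $30Bh$ from $z$. Their shortest paths to $P$ are disjoint and lie in the ball. One of these avoids the two edges, a contradiction.

The three paths end at distinct vertices of $P$. The middle one forms an ear through $z$ with each of the others. One of these two ears can replace the subpath between its ends without removing $u_p$.

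Let $F$ be induced by the $k_4$-clusters that meet the ball or the subpath of $P$ with positions within $50Bh$ of $p$. Let $s,t$ be the first and last vertices of $P$ in $F$, and let $d'\le102Bh$ be their distance. Joining $s$ and $t$ to the modified subpath inside their own clusters shows that $F$ has an $s$--$t$ path through $z$ and $u_p$. Let $Q$ be a shortest one. Since $z$ and $u_p$ have the same position and are at least $h/2$ apart, $|Q|\ge d'+h/2$.

The vertices $z$ and $u_p$ cut $Q$ into three segments. Any two of them, suitably oriented, form a tight pair in $F$ minus the rest of $Q$. Straighten each segment away from the other two. Lemma~\ref{apart} with $\theta=1/(6000B)$ shows that the passages have total length at least
\[\Big(1-\frac1{1000B}\Big)|Q|-o(h)\ge d'+\frac h4 .\]

\medskip
To finish, associate with each $h$-hub that covers a good position the interval of radius $60Bh$ around its position. Choose disjoint intervals greedily, in order of decreasing length. Their triples contain all covered good positions, so the chosen hubs satisfy $\sum h\ge d/(720B)$. The corresponding graphs $F$ are disjoint. Make all these replacements in $P$, and straighten the remaining subpaths of $P$. Distinct remaining subpaths meet distinct clusters, because their positions are far apart. The passages have total length at least $d+d/(2880B)-o(d)$, so we may take $\gamma=1/(3000B)$.
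\end{proof}

We can now lengthen a cycle past a hole.

\begin{proof}[Proof of Theorem~\ref{main}]
We first choose two paths $P_1,P_2$.

Suppose $H$ has an odd cycle $Z$ of length at most $D/N$. Take a vertex $v$ at distance at least $D/3$ from $Z$. Let $P_1,P_2$ be a fan from $v$ to $Z$ of minimum total length.

Otherwise put $Z=\emptyset$. Then all $(c+2)$-clusters are bipartite, by the bound on their diameter. Splitting a shortest path of length $D$ into portions shows that one of these clusters has two vertices at distance at least $r_{c(c+2)+1}$. Let $P_1,P_2$ be a tight pair between them in this cluster.

In both cases the total length $T$ is at least $r_{c(c+2)+1}$. Let $k$ be a sufficiently large constant. Using $k$-clusters, straighten each path away from the other and from $Z$. Close them to an even cycle $C$, using the appropriate arc of $Z$ in the first case. Then $|C|\ge T$.

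Consider a vertex of $P_i$ in a cluster that meets the other path or $Z$. Either it is counted by Lemma~\ref{apart} with $h=r_{k-c}$, or by minimality it is within $r_{k-c}$ of $Z$ along $P_i$. Taking $\theta=1/100$, we see that the passages make up at least $0.9|C|$. Choose $e$ so large that the passages of length at least $r_e$ still make up $0.8|C|$.

By Lemma~\ref{long} with $\rho=4\lambda$, each of these can be replaced, inside its own cluster, by a path that is at least $3\lambda$ times as long and has length at most $r_{k-c-1}\le T/N$. Make the replacements that preserve parity one at a time. Make the others two at a time, omitting one if necessary. We obtain even cycles whose lengths grow from $|C|$ to more than $2.3\lambda|C|$. Each step adds at least $2\sqrt n$ to the length and changes at most $4T/N$ edges. This contradicts $(**)$ for a hole in $[2|C|,2\lambda|C|]$.
\end{proof}

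\section{Graphs with only short runs}

In this section we show that Theorem~\ref{main} does not hold for any $\lambda>2$ if 4-cycles are allowed.

\begin{theorem}
For every $k\ge3$ there is a 3-connected cubic graph on $4k$ vertices in which every run $[\ell,\lambda\ell]$ with $\ell\ge5$ has $\lambda\le2+O(1/k)$.
\end{theorem}
\begin{proof}
Take $k$ disjoint 4-cycles $u_ix_iu_i'x_i'$, indexed modulo $k$, and add the edges $x_iu_{i+1}$ and $x_i'u_{i+1}'$. This graph, the crossed prism, is cubic and 3-connected. By parity, a cycle uses either exactly one edge from each of the $k$ added pairs, or an even number from each.

In the first case its length is at least $2k$. In the second case, suppose it uses exactly $j$ of the pairs. Its length is 4 if $j=0$, is $4j+2$ if $0<j<k$, and is $4k$ if $j=k$. So no multiple of 4 strictly between 4 and $2k$ is a cycle length. A run $[\ell,\lambda\ell]$ with $\ell\ge5$ and $\lambda\ge2$ therefore has $\ell>2k-4$ and $\lambda\ell<4k+2$.
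\end{proof}

\end{document}
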